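\documentclass[12pt,letterpaper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\zb}{\overline{z}}
\newcommand{\D}{\Omega}
\newcommand{\Dc}{\overline{\Omega}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\jz}{\langle\zeta\rangle}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}

\title[$L^p$ estimates for the $\dbar$-Neumann operator]
{Sharp $L^p$ Sobolev estimates for the $\dbar$-Neumann operator on convex
domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\D$ be a smooth bounded convex domain of finite type in $\C^n$, $n\geq 2$,
and let $1<p<\infty$ and $s\geq 0$. We prove that the Bergman projection on
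$(0,q)$-forms is bounded on $W^{s,p}$ for every $q$, and that the
$\dbar$-Neumann operator $N_q$ maps $W^{s,p}$ to $W^{s+2/m_q,p}$, where $m_q$ is
the $q$-type of $\D$. This gain is sharp, and it yields H\"older estimates with an
arbitrarily small loss. The Levi form need not be diagonalizable or have
comparable eigenvalues. In place of a parametrix, the proof uses commutators of
weighted Bergman projections with functions and with affine vector fields.
\end{abstract}

\maketitle

Our aim is to find the exact gain of the $\dbar$-Neumann operator in $L^p$ Sobolev
spaces on convex domains of finite type. Theorem \ref{Thm1} gives the estimates in
every dimension, in every form degree, and for all $1<p<\infty$. H\"older
estimates follow with an arbitrarily small loss. Our method does not remove this
loss; see Remark \ref{RemEnd}.

Outside the $L^2$ scale, the $\dbar$-Neumann problem is understood under
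hypotheses on the Levi form. Greiner and Stein \cite{GS} treated strongly
pseudoconvex domains, and Chang, Nagel, and Stein \cite{CNS} treated pseudoconvex
domains of finite type in $\C^2$. For finite type in higher dimensions, Fefferman,
Kohn, and Machedon \cite{FKM} proved H\"older estimates when the Levi form is
locally diagonalizable, and Koenig \cite{Ko1,Ko2} obtained sharp estimates when
its eigenvalues are comparable. Nagel and Stein \cite{NS} analyzed the Kohn
Laplacian on decoupled boundaries, where singular integrals of product type
appear. Finite type alone is not enough: Du \cite{Du} recently showed that bounded
solvability of $\dbar$ can fail on pseudoconvex domains of finite type. Convex
domains are the natural class to consider next, and to our knowledge the following
question has remained open.

\begin{question}\label{Question}
Does the $\dbar$-Neumann operator satisfy $L^p$ Sobolev and H\"older estimates on
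every smooth bounded convex domain of finite type?
\end{question}

Much of the surrounding theory is known on these domains. Building on McNeal's
kernel estimates \cite{Mc1}, McNeal and Stein \cite{MS} proved such estimates for
the Bergman projection on functions. Solution operators for $\dbar$ with the
optimal gain were constructed by Diederich, Fischer, and Forn\ae ss \cite{DFF} and
by Cumenge \cite{Cu}, and on the whole Sobolev scale by Yao \cite{Yao}. Those
operators are not the canonical ones. The missing link is the Bergman projection
on forms of positive degree. It is not accessible by the methods used for
functions, because $\dbar$-closed forms have no interior regularity.

We answer Question \ref{Question} affirmatively, starting from an idea of
\c{C}elik and \c{S}ahuto\u{g}lu \cite{CS}. They split a closed form into closed
pieces $u_j$, so that the canonical solution of $\dbar$ becomes a sum of
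commutators by way of the identity
\begin{equation}\label{EqnCS}
(I-P)\sum_j \phi_ju_j=-\sum_j[P,\phi_j]u_j .
\end{equation}
They take $\phi_j=\zb_j$ and study compactness in $L^2$. We apply the same device
to a high normal derivative of a closed form. The closed pieces are then the
constant coefficient derivatives of the form, and $P$ is a weighted Bergman
projection. This reduces Question \ref{Question} to an $L^p$ estimate for
commutators, which is Theorem \ref{Thm2}.

We also borrow the weighted $L^2$ technique of Donnelly and Fefferman \cite{DF}
and Berndtsson and Charpentier \cite{BC} (see \cite{Mc2} for its use with
invariant metrics), Beals's idea of reading symbol estimates from commutators
\cite{Bea}, and Bell's integration by parts against holomorphic functions
\cite{Bel}, which we adapt to forms.

\section{Background and Main Results}

Let $\D$ be a smooth bounded convex domain in $\C^n$, $n\geq2$. Its $q$-type $m_q$
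is the largest order of contact of $b\D$ with a complex affine subspace of
dimension $q$. Thus $m_1\geq\dots\geq m_{n-1}\geq 2$ and $m_n=1$. We assume
throughout that $\D$ has finite type, that is, $m=m_1<\infty$.

We work with $(0,q)$-forms, since the holomorphic degree plays no role, and
``closed'' always means $\dbar$-closed. Let $P_q$ be the orthogonal projection of
$L^2_{(0,q)}(\D)$ onto the closed forms, let $N_q$ be the inverse of
$\dbar\dbar^*+\dbar^*\dbar$, and put $S_q=\dbar^*N_q$ and $S_{n+1}=0$. Then $S_qf$
is the solution of $\dbar v=P_qf$ that is orthogonal to the closed forms. The
formulas of Kohn and Range read
\begin{equation}\label{EqnRange}
P_q=I-S_{q+1}\dbar,\qquad N_q=S_q^*S_q+S_{q+1}S_{q+1}^*;
\end{equation}
see \cite{St}. We write $W^{s,p}$ for the forms on $\D$ whose coefficients are
restrictions of elements of the Bessel potential space on $\C^n$. The norm is
$\|\cdot\|_{s,p}$, and $\|\cdot\|_p=\|\cdot\|_{0,p}$. An operator is called bounded
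on these spaces if it extends boundedly from the forms that are smooth on $\Dc$.

\begin{theorem}\label{Thm1}
Let $\D$ be a smooth bounded convex domain of finite type in $\C^n$, $n\geq2$, and
let $1<p<\infty$ and $s\geq0$. Then the following operators are bounded:
\begin{itemize}
\item[i.] $P_q:W^{s,p}\to W^{s,p}$ for $0\leq q\leq n$,
\item[ii.] $S_q,\ S_q^*:W^{s,p}\to W^{s+1/m_q,p}$ for $1\leq q\leq n$,
\item[iii.] $N_q:W^{s,p}\to W^{s+2/m_q,p}$ for $1\leq q\leq n$.
\end{itemize}
\end{theorem}

The heart of the theorem is i.\ for $1\leq q\leq n-2$. The case $q=0$ is due to
McNeal and Stein, and the statements about $P_{n-1}$, $S_n$, and $N_n$ reduce to
the Dirichlet problem. Our proof of i.\ treats all $q$ at once and uses no kernel
estimates. Parts ii.\ and iii.\ are deduced from i.\ and Yao's solution operator.

\begin{remark}
The gain in iii.\ cannot be improved, already for $p=2$ and $s=0$. Suppose that
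$q\leq n-1$ and that $N_q$ maps $L^2$ to $W^{2\varepsilon,2}$. By interpolation,
$N_q^{1/2}$ maps $L^2$ to $W^{\varepsilon,2}$. This is a subelliptic estimate of
order $\varepsilon$, so $\varepsilon\leq1/m_q$ by Catlin's theorem \cite{Ca}.
\end{remark}

To state the second theorem, assume that $0\in\D$. Compose the Minkowski
functional of $\D$ with a smooth convex nondecreasing function that is constant
near $0$ and is the identity on $[1/2,\infty)$, and subtract $1$. The result is a
smooth convex defining function $\rho$ on $\C^n$ whose derivatives of positive
order are bounded. We put
\[r=-\rho,\qquad \psi=-\log r.\]
Let $L^2_t$ be the space of forms with $\|f\|_{(t)}=\|r^{t/2}f\|_2<\infty$, and let
$P^t_q$ be the orthogonal projection onto the closed $(0,q)$-forms in $L^2_t$.

\begin{theorem}\label{Thm2}
Let $\D$ be a smooth bounded convex domain of finite type $m$ in $\C^n$. There is
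$t_0$ with the following property. Let $t\geq t_0$, $0\leq q\leq n-1$, and
$1<p<\infty$, and let $\phi$ be a Lipschitz function on $\Dc$. Then there is $C$
such that
\[\|r^{t/2}P^t_qf\|_p\leq C\|r^{t/2}f\|_p\quad\text{and}\quad
\|r^{t/2}[P^t_q,\phi]f\|_p\leq C\|r^{t/2+1/m}f\|_p\]
for all $(0,q)$-forms $f\in L^2_t$.
\end{theorem}

\begin{remark}
Rescaling the domain near a boundary point distorts the metric on forms without
bound, so the rescaled problems are not uniformly elliptic when $q\geq1$. However,
a small dilation or rotation of a single orthonormal coordinate changes the metric
only slightly, whatever the distortion. We show that $P^t_q$ varies smoothly under
these maps. This is what the Marcinkiewicz multiplier theorem requires.
\end{remark}

\section{Proofs of Theorems \ref{Thm1} and \ref{Thm2}}

The first five lemmas lead to Theorem \ref{Thm2}, and the last two allow us to
remove the weight. Constants implied by $\lesssim$ never depend on the forms or on
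the points $z,w\in\D$. The forms $d\zb_J$ are orthonormal, vector fields act on
coefficients, and $\iota_j$ is the adjoint of $d\zb_j\wedge$. We set
\[\vartheta=-\sum_j\iota_j\frac{\partial}{\partial z_j},\qquad
\nu=\sum_j\frac{\partial\rho}{\partial z_j}\iota_j,\qquad\text{so that}\qquad
\vartheta(rf)=r\vartheta f+\nu f.\]
A form $f$ that is smooth on $\Dc$ is in the domain of $\dbar^*$ exactly when
$\nu f=0$ on $b\D$, and then $\dbar^*f=\vartheta f$.

For $w\in\D$ let
\[B_w=\{V\in\C^n: w+\lambda V\in\D\text{ for all }\lambda\in\C,\ |\lambda|\leq1\}.\]
This is the open unit ball of a norm $|\cdot|_w$. Its John ellipsoid is unique,
hence circled. So there are unitary coordinates $z_1,\dots,z_n$ and numbers
$\tau_j>0$, all depending on $w$, such that the coordinates
$\zeta_j=(z_j-w_j)/\tau_j$ satisfy
\[\{|\zeta|<1\}\subset w+B_w\subset\{|\zeta|<2n\}.\]
With $\jz=(1+|\zeta|^2)^{1/2}$ we define two functions of $z\in\D$:
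\[R=\jz\frac{r(w)}{r(z)},\qquad \Lambda=\Lambda_w=\jz^2\frac{r(w)}{r(z)}.\]
The first lemma is a version of McNeal's geometry \cite{Mc1}.

\begin{lemma}\label{LemGeom}
Let $z,w\in\D$ and $V\in\C^n$. Then
\begin{itemize}
\item[i.] $\tau_j\lesssim r(w)^{1/m}$, and every derivative of $r$ in the real
coordinates of $\zeta$ satisfies $|\partial^\gamma_\zeta r|\leq C_\gamma r(w)\jz^m$
on $\C^n$,
\item[ii.] $R\geq1/2$, and hence $\Lambda\geq\jz/2$,
\item[iii.] $|V|_w\lesssim\jz R^{-1/m}|V|_z$ and $|V|_z\lesssim\Lambda^m|V|_w$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $r$ is concave, $0<r<2r(w)$ on $w+B_w$. To bound $\tau_j$ we may assume that
$w$ is near $b\D$. Let $|V|=1$. By finite type and compactness, the Taylor
polynomial of degree $m$ of $\lambda\mapsto r(w+\lambda V)-r(w)$ has a coefficient
whose modulus is bounded below. Hence $c\delta^m\leq r(w)+C\delta^{m+1}$ whenever
$\delta V\in B_w$ and $0<\delta\leq1$. We may decrease $\delta$ to $c/2C$ if it is
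larger. As $\D$ is bounded, it follows that $\tau_j^m\lesssim r(w)$. Therefore
each $\zeta$-derivative of $r/r(w)$ of order at least $m$ is bounded on $\C^n$.
Since $r/r(w)$ is bounded on $\{|\zeta|<1\}$, so is its Taylor polynomial of degree
$m-1$ at $\zeta=0$. That polynomial thus has bounded coefficients, and i.\ follows.

The point $z^*=w-(z-w)/\jz$ is in $\D$, and $w=\theta z+(1-\theta)z^*$ with
$\theta=1/(1+\jz)$. By concavity,
\begin{equation}\label{EqnConcave}
r(w+\theta V)\geq\theta\, r(z+V)\quad\text{for all }V\in\C^n.
\end{equation}
Taking $V=0$ gives ii.

Let $|V|_z\leq1$ and $|\lambda|\leq R^{1/m}$. Part i., with $z$ as base point,
gives $r(z+\lambda V)\geq-CRr(z)$. So $r(w+\theta\lambda V)\geq-Cr(w)$ by
\eqref{EqnConcave}, and concavity gives $r(w+\theta\lambda V/(C+2))>0$. This proves
the first inequality in iii. Finally, if $|V|_w\leq1$ and $|\lambda|\leq1$, then
i.\ gives $r(z+\lambda V)\geq r(z)-C|\lambda|r(w)\jz^m$. This is positive for
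$|\lambda|\leq c\Lambda^{-m}$, which proves the second inequality.
\end{proof}

\begin{lemma}\label{LemCover}
Let $M=2n(m+2)+1$. There are points $w_i\in\D$ such that the sets
$w_i+\frac18B_{w_i}$ cover $\D$ and $\sum_i\Lambda_{w_i}^{-M}$ is bounded on $\D$.
\end{lemma}

\begin{proof}
If $d=|z-w|_w<1$, convexity gives $(1-d)B_w\subset B_z\subset(1+d)B_w$. Choose a
maximal disjoint family of sets $w_i+\frac1{20}B_{w_i}$. Each set
$z+\frac1{20}B_z$ meets one of them, and then $B_z\subset\frac{21}{19}B_{w_i}$ and
$|z-w_i|_{w_i}<\frac18$.

Fix $z$ and $K\geq1$. If $\Lambda_{w_i}(z)\leq K$, then Lemma \ref{LemGeom} gives
\[cK^{-1}B_z\subset B_{w_i}\quad\text{and}\quad w_i+B_{w_i}\subset z+CK^{m+1}B_z.\]
By comparing volumes we see that there are at most $CK^{2n(m+2)}$ such indices
$i$. Now sum over $K=1,2,4,\dots$.
\end{proof}

\begin{lemma}\label{LemWeight}
For every $b_0$ there is $t_0$ such that, for $t\geq t_0$, $0\leq b\leq b_0$, and
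$w\in\D$,
\[\|\Lambda_w^bP^t_qf\|_{(t)}\lesssim\|\Lambda_w^bf\|_{(t)}.\]
\end{lemma}

\begin{proof}
Write $H_\varphi(V)=\sum\varphi_{z_j\zb_k}V_j\overline{V}_k$. We use two known
facts. The first is a form of H\"ormander's estimate
\cite[Theorem VIII.6.1]{Dem}. Let $G\Subset\D$ be a convex domain, let $\varphi$
be smooth and strictly plurisubharmonic on $\overline G$, and let
$\|\cdot\|_{[\varphi]}$ be the norm of $L^2(G,e^{-\varphi})$. Suppose that $y$ is
orthogonal to the closed forms in this space and that
$\dbar y=\sum_i\dbar h_i\wedge y_i$, where the $h_i$ are real functions with
$|\partial h_i(V)|^2\leq c_i^2H_\varphi(V)$. Then
\begin{equation}\label{EqnHor}
\|y\|_{[\varphi]}\leq\sum_ic_i\|y_i\|_{[\varphi]}.
\end{equation}

The second fact is the existence of the universal barrier
\cite[Theorems 2.1.1 and 2.5.1]{NN}. It is a smooth convex function $\beta$ on
$\D$ whose real Hessian satisfies $d\beta(V)^2\leq C\operatorname{Hess}\beta(V,V)$,
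and $z+V\in\D$ whenever $\operatorname{Hess}_z\beta(V,V)<1$. Note that $4H_\beta(V)$
is the sum of the values of the Hessian at $V$ and $iV$. After multiplying $\beta$
by a small constant we therefore have
\[|\partial\beta(V)|^2\leq\tfrac12H_\beta(V),\qquad |V|_z^2\lesssim H_\beta(V).\]

For small $\kappa>0$ put
\[\omega=2b\big(\log(1+\kappa R^2)-\psi\big),\qquad\varphi=t\psi+\omega.\]
Since $R\geq1/2$ and $R^2r=r(w)\Lambda$, the function $e^\omega$ is comparable to
$(r(w)\Lambda)^{2b}$, with constants depending only on $\kappa$ and $b_0$. The
function $\log R$ is plurisubharmonic, hence so is $\log(1+\kappa R^2)$. Also
$H_\psi\geq|\partial\psi|^2$. So for $t>2b_0$,
\[H_{\varphi+2\beta}(V)\geq(t-2b_0)|\partial\psi(V)|^2+2H_\beta(V).\]
By Lemma \ref{LemGeom},
$|\partial\log\jz^2(V)|\lesssim|V|_w/\jz\lesssim R^{-1/m}|V|_z$. As
$x/(1+x)\leq\min\{1,x^{1/2m}\}$ for $x>0$, we obtain
\[|\partial\omega(V)|\leq6b_0|\partial\psi(V)|+Cb_0\kappa^{1/2m}|V|_z.\]
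We can thus fix $\kappa$ and $t_0$, independent of $w$, so that
$|\partial\omega|^2\leq\frac1{16}H_{\varphi+2\beta}$ for $t\geq t_0$. We also have
$|\partial\beta|^2\leq\frac14H_{\varphi+2\beta}$.

Let $u$ be the projection of $f$ onto the closed forms in $L^2(G,r^t)$. Let $y$ be
the solution of $\dbar y=\dbar(e^\omega u)$ that is minimal in
$L^2(G,e^{-\varphi-\beta})$. Then $e^\beta y$ is orthogonal to the closed forms in
$L^2(G,e^{-\varphi-2\beta})$, and
\[\dbar(e^\beta y)=\dbar\omega\wedge e^{\beta+\omega}u+\dbar\beta\wedge e^\beta y.\]
By \eqref{EqnHor} with the weight $\varphi+2\beta$, we have
$\|y\|_{[\varphi]}\leq\frac14\|e^\omega u\|_{[\varphi]}+\frac12\|y\|_{[\varphi]}$.
Hence $\|y\|_{[\varphi]}\leq\frac12\|e^\omega u\|_{[\varphi]}$. In
$L^2(G,e^{-\varphi})$ the form $e^\omega(f-u)$ is orthogonal to the closed form
$e^\omega u-y$. So, in that space,
\[\|e^\omega u\|^2=\langle e^\omega f,e^\omega u-y\rangle+\langle e^\omega u,y\rangle
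\leq\tfrac32\|e^\omega f\|\,\|e^\omega u\|+\tfrac12\|e^\omega u\|^2.\]
That is, $\int_G|u|^2e^\omega r^t\leq9\int_G|f|^2e^\omega r^t$.

Now let $G$ increase to $\D$. The forms $u$, extended by zero, are bounded in
$L^2_t$. Every weak limit is closed and differs from $f$ by a form orthogonal to
the closed forms, so it equals $P^t_qf$. The estimate passes to the weak limit.
\end{proof}

Let $\X$ consist of the $4n$ real vector fields
\[X=\ell\frac{\partial}{\partial\zeta_j}+\overline\ell
\frac{\partial}{\partial\overline\zeta_j},\qquad
\ell\in\{1,\,i,\,\zeta_j,\,i\zeta_j\},\quad1\leq j\leq n.\]
They generate translations, dilations, and rotations of the individual
coordinates. By Lemma \ref{LemGeom},
$|X_1\cdots X_kr|/r\lesssim\Lambda^{m+k+1}$. The chain rule then gives
\begin{equation}\label{EqnPsi}
|X_1\cdots X_k\psi|\leq C_k\Lambda^{(m+2)k}\quad\text{for }X_1,\dots,X_k\in\X,\ k\geq1.
\end{equation}
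We keep writing forms in the unitary frame $d\zb_J$; only the base variable is
rescaled. Let $\Pi_j=d\zb_j\wedge\iota_j$ be the projection that collects the terms
containing $d\zb_j$. Let $\E_b$ be the Fr\'echet space of smooth forms $f$ on $\D$
with $r^{|\gamma|-b}\partial^\gamma f\in L^2_t$ for all $\gamma$. These spaces serve
only to justify computations, and no uniformity in $w$ is needed for them.

\begin{lemma}\label{LemComm}
Let $b_0\geq1$, let $t\geq t_0$ be as in Lemma \ref{LemWeight}, and put $P=P^t_q$.
Then $P$ is continuous on $\E_b$ for $0\leq b\leq b_0$. For $X\in\X$ as above, put
\[a=\partial\ell/\partial\zeta_j\in\{0,1,i\},\qquad
A=tX\psi+2(\operatorname{Re}a)(\Pi_j-I).\]
Then on $\E_1$ we have
\[[P,X]=PA(I-P)-\overline a\,[P,\Pi_j].\]
\end{lemma}

\begin{proof}
Let $f\in\E_b$, $u=Pf$, and $v=f-u$. For a fixed $w$ the weight $\Lambda_w$ is
comparable to $1/r$, so $r^{-b}v\in L^2_t$ by Lemma \ref{LemWeight}. The form $v$
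solves the elliptic system
\[\dbar v=\dbar f,\qquad\vartheta v+t\nu v/r=0.\]
Rescale a ball with center $z$ and radius $cr(z)$ to the unit ball. The system then
has constant principal part and uniformly smooth lower order terms. Summing the
interior estimates over a Whitney covering gives $v\in\E_b$, with continuous
dependence on $f$.

Next, the closed forms that are smooth on $\Dc$ are dense among the closed forms in
$L^2_t$. Indeed, $r((1-\varepsilon)z)\geq(1-\varepsilon)r(z)$, so the pullbacks by
$z\mapsto(1-\varepsilon)z$ are uniformly bounded on $L^2_t$ and tend strongly to
the identity. After pulling back, one can mollify.

Now let $f\in\E_1$. The Lie derivative along $X$ is
$\mathcal L=X+\overline a\Pi_j$. It commutes with $\dbar$, because the flow of $X$
is holomorphic. Hence $P\mathcal Lu=\mathcal Lu$. If $h$ is closed and smooth on
$\Dc$, then so is $\mathcal Lh$. Since $\operatorname{div}X=2\operatorname{Re}a$,
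integration by parts in $L^2_t$ gives
\[\langle\mathcal Lv,h\rangle=\langle\mathcal Lv,h\rangle+\langle v,\mathcal Lh\rangle
=\langle Av,h\rangle.\]
There is no boundary term because $v/r\in L^2_t$. By density,
$P\mathcal Lv=PAv$. Thus $P\mathcal Lf-\mathcal LPf=PA(I-P)f$, as claimed.
\end{proof}

The next lemma concerns scalar functions of $\zeta\in\C^n$.

\begin{lemma}\label{LemLp}
Let $T$ be a continuous linear map from $C^\infty(\C^n)$ to the functions in
$W^{4n+1,2}(\C^n)$ that are supported in some fixed compact set. Assume that $Tf$
depends only on the restriction of $f$ to $\{|\zeta|\leq2n\}$, and that
\[\big\|\jz^{3n+1}[X_1,[\dots[X_k,T]\dots]]f\big\|_2\leq\|f\|_2\]
for $0\leq k\leq4n+1$, $X_1,\dots,X_k\in\X$, and $f\in C^\infty_0(\C^n)$. Then
$\|Tf\|_p\leq C\|f\|_p$ for $1<p<\infty$, where $C$ depends only on $n$ and $p$.
\end{lemma}

\begin{proof}
Write $x\in\mathbb R^{2n}$ for $\zeta$. Put $e_\xi(x)=e^{ix\cdot\xi}$, and call
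$\sigma(x,\xi)=e_{-\xi}(x)(Te_\xi)(x)$ the symbol of $T$. Let $X_x$ and $X_\xi$
denote $X$ acting in $x$ and in $\xi$. The symbol of $[X,T]$ is $X_x\sigma$ for a
translation, $(X_x-X_\xi)\sigma$ for a dilation, and $(X_x+X_\xi)\sigma$ for a
rotation.

Let $\Theta$ be a product of at most $2n$ dilation and rotation fields in $\xi$,
and let $|\gamma|\leq2n+1$. By the formulas above, $\partial_x^\gamma\Theta\sigma$
is a combination of symbols of commutators of length at most $4n+1$. The
coefficients are polynomials in $x$ of degree at most $2n$. Apply the hypothesis
to $e_\xi$ times a fixed cutoff function. We get
\[\|\partial_x^\gamma\Theta\sigma(\cdot,\xi)\|_1\lesssim
\|\langle x\rangle^{n+1}\partial_x^\gamma\Theta\sigma(\cdot,\xi)\|_2\lesssim1\]
uniformly in $\xi$. So the Fourier transform of $\sigma$ in $x$ satisfies
$|\Theta\widehat\sigma(\eta,\xi)|\lesssim\langle\eta\rangle^{-2n-1}$.

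In each complex coordinate plane, with real coordinates $(\xi',\xi'')$, consider
$\xi'\partial_{\xi'}$, $\xi''\partial_{\xi''}$, and their product. Each is a
combination, with bounded coefficients, of products of at most two dilation and
rotation fields. Hence
\[|\xi^\alpha\partial_\xi^\alpha\widehat\sigma(\eta,\xi)|\lesssim
\langle\eta\rangle^{-2n-1}\quad\text{for }\alpha\in\{0,1\}^{2n}.\]
By the Marcinkiewicz theorem \cite[Chapter IV, Theorem $6'$]{Ste}, the Fourier
multiplier operator $T_\eta$ with symbol $\widehat\sigma(\eta,\cdot)$ has norm
$O(\langle\eta\rangle^{-2n-1})$ on $L^p$. By Fourier inversion,
$Tf=(2\pi)^{-2n}\int e_\eta\,T_\eta f\,d\eta$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Let $c=M+1+(m+2)(4n+1)$ and $b_0=c+3n+1$, and take $t_0$ from Lemma
\ref{LemWeight}. Fix $t\geq t_0$, and put $P=P^t_q$ and
$\mathcal P=r^{t/2}Pr^{-t/2}$.

Given $w$, let $\chi$ be the convolution of the characteristic function of
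$w+\frac14B_w$ with a fixed mollifier in $\zeta$ supported in $\{|\zeta|<1/8\}$.
Then $\chi=1$ on $w+\frac18B_w$, and the $\zeta$-derivatives of $\chi$ are bounded
uniformly in $w$. The support of $\chi$ lies in $w+\frac12B_w$, where
$r\approx r(w)$ and $\Lambda\approx1$. Consider
\[T=\Lambda^{M+1}\mathcal P\chi,\]
with $Tf$ extended by zero outside $\D$. For smooth $f$, Lemma \ref{LemComm} gives
$r^{-t/2}Tf\in\E_{b_0-M-1}\subset\E_{4n+1}$. So $Tf\in W^{4n+1,2}(\C^n)$, with
continuous dependence on $f$.

We compute a commutator of $T$ with $k\leq4n+1$ fields from $\X$ by the Leibniz
rule. Each field either differentiates a multiplication operator or meets a factor
$P$, and then we use Lemma \ref{LemComm}. In both cases at most one new derivative
of $\psi$ appears. In particular, the forms to which that lemma is applied lie in
$\E_{b_0-k}\subset\E_1$. The commutator is therefore a sum of a bounded number of
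terms
\[r^{t/2}A_0PA_1P\cdots PA_l\,r^{-t/2}\chi'.\]
Here $\chi'$ is bounded and supported in $\operatorname{supp}\chi$, and the $A_i$
are matrix functions. The derivatives of $\log\jz$ along $\X$ are bounded, so
\eqref{EqnPsi} gives $|A_i|\lesssim\Lambda^{c_i}$ with $c_i\geq0$ and
$\sum c_i\leq c$. We use $\jz\lesssim\Lambda$ and apply Lemma \ref{LemWeight} to
each factor $P$ in turn:
\[\big\|\jz^{3n+1}r^{t/2}A_0P\cdots PA_l\,r^{-t/2}\chi'f\big\|_2
\lesssim\|\Lambda^{b_0}\chi'f\|_2\lesssim\|f\|_2.\]
The affine change of variables from $z$ to $\zeta$ does not alter operator norms
on any $L^p$. Lemma \ref{LemLp}, applied to the matrix entries of $T$, now yields
\begin{equation}\label{EqnLocal}
\|\Lambda_w^{M+1}\mathcal PF\|_p\lesssim\|F\|_p
\quad\text{for }F\in L^2\cap L^p\text{ vanishing outside }w+\tfrac18B_w.
\end{equation}

Partition $\D$ into measurable sets $\D_i\subset w_i+\frac18B_{w_i}$. Let
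$F=r^{t/2}f$, and let $F_i$ equal $F$ on $\D_i$ and zero elsewhere. H\"older's
inequality and Lemma \ref{LemCover} show that, for any forms $G_i$,
\begin{equation}\label{EqnSum}
\Big\|\sum_i|G_i|\Big\|_p^p\lesssim\sum_i\|\Lambda_{w_i}^MG_i\|_p^p.
\end{equation}
Taking $G_i=\mathcal PF_i$ and using \eqref{EqnLocal} proves the first estimate.

For the second, let $\phi_i=\phi-\phi(w_i)$ and
$G_i=[\mathcal P,\phi]F_i=\mathcal P(\phi_iF_i)-\phi_i\mathcal PF_i$. By Lemma
\ref{LemGeom}, $|\phi_i|\lesssim r(w_i)^{1/m}\Lambda_{w_i}$. So \eqref{EqnLocal}
gives
\[\|\Lambda_{w_i}^MG_i\|_p\lesssim r(w_i)^{1/m}\|F_i\|_p\lesssim\|r^{1/m}F_i\|_p,\]
and \eqref{EqnSum} completes the proof.
\end{proof}

From now on the coordinates $z$ are fixed. Choose a real function
$\lambda\in C^\infty(\Dc)$ that equals $(\sum|\rho_{z_j}|^2)^{-1}$ on a neighborhood
$U$ of $b\D$ in $\Dc$. Put
\[L=\lambda\sum_j\rho_{\zb_j}\frac{\partial}{\partial z_j},\qquad
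E=\lambda\,\dbar\rho\wedge,\qquad D=-(\vartheta E+E\vartheta).\]
Then $L\rho=1$ on $U$, and $D-L$ is multiplication by a smooth matrix function.

\begin{lemma}\label{LemBell}
Let $t\geq2$ be an integer. Let $\alpha$ be a $(0,q+1)$-form that is smooth on
$\Dc$, supported in $U$, and in the domain of $\dbar^*$. Put $v=\dbar^*\alpha$.
Then
\[g=D^tv+tED^{t-1}(\nu v/r)\]
is smooth on $\Dc$, and $P^t_qg=0$.
\end{lemma}

\begin{proof}
On $U$ we have $\nu E+E\nu=I$ and $[D,r]=-I$. Since $\vartheta^2=E^2=0$, the
operator $D$ commutes with $\vartheta$ and $E$. Hence on $U$ it also commutes with
$\nu=[\vartheta,r]$. Moreover $\nu^2=0$ and $\nu\vartheta=-\vartheta\nu$.

Write $\nu\alpha=r\mu$, with $\mu$ smooth on $\Dc$. Then $\nu\mu=0$ and
$\nu v=-\vartheta(r\mu)=-r\vartheta\mu$, so $g$ is smooth. Put
$W=D^t\alpha+tED^{t-1}\mu$. The relations above give
\begin{align*}
\nu W&=D^t(r\mu)+tD^{t-1}\mu=rD^t\mu,\\
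\vartheta W&=D^tv-tD^t\mu-tED^{t-1}\vartheta\mu=g-tD^t\mu.
\end{align*}
Therefore $\vartheta(r^tW)=r^t\vartheta W+tr^{t-1}\nu W=r^tg$. So $g$ is orthogonal
in $L^2_t$ to the closed forms that are smooth on $\Dc$. We saw in the proof of
Lemma \ref{LemComm} that these are dense among the closed forms.
\end{proof}

We write $\nabla^jh$ for the collection of all derivatives of $h$ of order at most
$j$.

\begin{lemma}\label{LemHarm}
Let $k\geq2$ and $1<p<\infty$. Let $v$ be a $(0,q)$-form that is smooth on $\Dc$,
has harmonic coefficients, and satisfies $\nu v=0$ on $b\D$. Then
\begin{itemize}
\item[i.] $\|r^k\nabla^{2k-1}(\nu v/r)\|_p\lesssim\|v\|_{k-1,p}$,
\item[ii.] $\|v\|_{k,p}\lesssim\|r^kL^{2k}v\|_p+\|\dbar v\|_{k-1,p}+\|v\|_{k-1,p}$.
\end{itemize}
\end{lemma}

\begin{proof}
Interior estimates on Whitney balls give, for $j\geq0$,
\begin{equation}\label{EqnInt}
\|r^{j+1}\nabla^1h\|_p\lesssim\|r^jh\|_p+\|r^{j+2}\Delta h\|_p.
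\end{equation}
In particular,
\begin{equation}\label{EqnHarm}
\|r^j\nabla^{j+l}h\|_p\lesssim\|h\|_{l,p}\quad\text{if }\Delta h=0\text{ and }j,l\geq0.
\end{equation}

Let $F=\nu v$. It vanishes on $b\D$, and $\Delta F$ is a first order operator
applied to $v$. The $L^p$ estimates for the Dirichlet problem give
$\|F\|_{k,p}\lesssim\|v\|_{k-1,p}$. By \eqref{EqnInt}, \eqref{EqnHarm}, and
induction,
\begin{equation}\label{EqnF}
\|r^j\nabla^{k+j}F\|_p\lesssim\|v\|_{k-1,p}\quad\text{for }j\geq0.
\end{equation}
Hardy's inequality gives $\|F/r\|_{k-1,p}\lesssim\|F\|_{k,p}$. Also
$r|\nabla^l(F/r)|\lesssim|\nabla^lF|+|\nabla^{l-1}(F/r)|$. A second induction shows
that $\|r^j\nabla^{k-1+j}(F/r)\|_p\lesssim\|v\|_{k-1,p}$ for $j\geq0$. The case
$j=k$ is i.

Contraction with $\overline L$ is the operator $\lambda\nu$. So $\overline Lv$
differs from $\lambda\nu\dbar v+\dbar(\lambda F)$ by a smooth matrix times $v$. As
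$\dbar v$ is harmonic, \eqref{EqnHarm} and \eqref{EqnF} give
\[\|r^k\nabla^{2k-1}\overline Lv\|_p\lesssim\|\dbar v\|_{k-1,p}+\|v\|_{k-1,p}.\]
Let $Z=L+\overline L$. This is a real normal field with $Zr=-2$ on $U$, and
$|Z^{2k}v-L^{2k}v|\lesssim|\nabla^{2k-1}\overline Lv|+|\nabla^{2k-1}v|$. So
$\|r^kZ^{2k}v\|_p$ is bounded by the right side of ii. Integrating
$|h|^pZ(r^{jp+1})$ by parts gives
$\|r^jh\|_p\lesssim\|r^{j+1}Zh\|_p+\|r^{j+1}h\|_p$. We apply this to $h=Z^{k+j}v$
for $0\leq j<k$ and use \eqref{EqnHarm}:
\[\|Z^kv\|_p\lesssim\|r^kZ^{2k}v\|_p+\|v\|_{k-1,p}.\]

It remains to show that $\|v\|_{k,p}\lesssim\|Z^kv\|_p+\|v\|_{k-1,p}$. We use the
inequality
\[\|h\|_{1,p}\lesssim\|Zh\|_p+\|\Delta h\|_{-1,p}+\|h\|_p.\]
For harmonic $h$ it is the classical fact that the normal derivative controls the
gradient in $L^p(\D)$; see \cite{Det}. The general case follows by subtracting from
$h$ the solution $h_0\in W^{1,p}_0$ of $\Delta h_0=\Delta h$. Take
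$h=Z^j\partial^\gamma v$ with $j+|\gamma|=k-1$. Then
$\Delta h=[\Delta,Z^j]\partial^\gamma v$ has order at most $k$ in $v$, and so
\[\sum_{|\gamma|=k-j}\|Z^j\partial^\gamma v\|_p\lesssim
\sum_{|\gamma|=k-j-1}\|Z^{j+1}\partial^\gamma v\|_p+\|v\|_{k-1,p}.\]
Combining these inequalities for $j=0,\dots,k-1$ proves ii.
\end{proof}

For parts ii.\ and iii.\ of Theorem \ref{Thm1} we need the following consequence of
\cite[Theorem 1.1]{Yao}.

\begin{proposition}[Yao]\label{PropYao}
Let $\D$ be a smooth bounded convex domain of finite type in $\C^n$, and let
$1\leq q\leq n$. There is a linear operator $\mathcal H_q$ from $(0,q)$-forms to
$(0,q-1)$-forms that is bounded from $W^{s,p}$ to $W^{s+1/m_q,p}$ for all
$s\in\mathbb R$ and $1<p<\infty$, and such that $\dbar\mathcal H_qf=f$ whenever
$\dbar f=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm1}]
We begin with i. Since $P_n=I$, let $q\leq n-1$. Fix an integer
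$k\geq\max\{n,t_0/2\}$ and put $t=2k$. Note that $W^{k,p}\subset L^2$. We first show
that, for all $1<p<\infty$,
\begin{equation}\label{EqnHigh}
\|P_qf\|_{k,p}\lesssim\|f\|_{k,p}\quad\text{for }f\text{ smooth on }\Dc.
\end{equation}

Let $G$ be the Dirichlet Green operator of $\dbar\vartheta+\vartheta\dbar=-\Delta/4$.
Let $h$ be the form with harmonic coefficients that equals $\dbar Gf$ on $b\D$.
Then
\[f=\dbar\vartheta Gf+\vartheta(\dbar Gf-h)+\vartheta h.\]
Each term is bounded in $W^{k,p}$ by $C\|f\|_{k,p}$. The first is closed, and the
second is in the range of $\dbar^*$. So it is enough to treat $\vartheta h$. In
other words, we may assume that $\Delta f=0$ and $\vartheta f=0$.

Put $u=P_qf$, $v=f-u$, and $\alpha=N_{q+1}\dbar f$. These forms are smooth on $\Dc$,
because the $\dbar$-Neumann problem is globally regular on smooth bounded convex
domains \cite{BS}. We have $\dbar\alpha=0$ and $\dbar^*\alpha=v$, so
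$\|\alpha\|_2\lesssim\|v\|_2\leq\|f\|_2$. Also $\vartheta v=0$, $\nu v=0$ on $b\D$,
and $-\Delta v/4=\vartheta\dbar f=0$. Thus $u$ and $v$ have harmonic coefficients.

Fix a smooth function $\chi_0$ that is supported in $U$ and equals $1$ near $b\D$.
Let $g$ be the form that Lemma \ref{LemBell} associates with $\chi_0\alpha$. The
difference $\dbar^*(\chi_0\alpha)-v$ is supported in a fixed compact subset of
$\D$. By interior regularity, each of its derivatives is bounded by $C\|f\|_2$. The
operator $D^t-L^t$ has order at most $2k-1$. So \eqref{EqnHarm} and part i.\ of
Lemma \ref{LemHarm} give
\[\|r^k(L^tv-g)\|_p\lesssim\|v\|_{k-1,p}+\|f\|_2.\]

Now write $L^tu=\sum_{|\gamma|\leq t}\phi_\gamma\,\partial^\gamma u$, with scalar
functions $\phi_\gamma\in C^\infty(\Dc)$. Each $\partial^\gamma u$ is closed. By
\eqref{EqnCS} and the fact that $P^t_qg=0$,
\[L^tv=P^t_q(L^tv-g)+(I-P^t_q)L^tf+
\sum_{|\gamma|\leq t}[P^t_q,\phi_\gamma]\,\partial^\gamma u.\]
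Theorem \ref{Thm2} and \eqref{EqnHarm} therefore imply that
\[\|r^kL^{2k}v\|_p\lesssim\|f\|_{k,p}+\|v\|_{k-1,p}+\|r^{k+1/m}\nabla^{2k}u\|_p.\]
Since $\dbar v=\dbar f$, part ii.\ of Lemma \ref{LemHarm} gives the same bound for
$\|v\|_{k,p}$. The factor $r^{1/m}$ is small near $b\D$, and $u$ is harmonic. So
for every $\varepsilon>0$,
\[\|r^{k+1/m}\nabla^{2k}u\|_p\leq\varepsilon\|u\|_{k,p}+C_\varepsilon\|u\|_2.\]
Also $\|v\|_{k-1,p}\leq\varepsilon\|v\|_{k,p}+C_\varepsilon\|v\|_2$. All these norms
are finite. We take $\varepsilon$ small and absorb, which gives
$\|v\|_{k,p}\lesssim\|f\|_{k,p}$. This proves \eqref{EqnHigh}.

To reach small $s$, let $p'$ be the conjugate exponent and
$0<\varepsilon<\min\{1/p,1/p'\}$. Consider the densely nested spaces
\[Y_1=W^{k,p},\quad Y_2=W^{\varepsilon,p},\quad Y_3=W^{-\varepsilon,p},\quad
Y_4=(W^{k,p'})^*.\]
For this range of $\varepsilon$ we have $Y_2=(W^{-\varepsilon,p'})^*$ and
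$Y_3=(W^{\varepsilon,p'})^*$. The spaces $W^{s,p}$, $s\in\mathbb R$, form a complex
interpolation scale \cite{Tr}. So $Y_2$ is a complex interpolation space between
$Y_1$ and $Y_3$, and by duality $Y_3$ is one between $Y_2$ and $Y_4$. In this
situation Wolff's theorem \cite{Wo} says that $Y_2$ and $Y_3$ are complex
interpolation spaces between $Y_1$ and $Y_4$. By \eqref{EqnHigh} and
self-adjointness, $P_q$ is bounded on $Y_1$ and $Y_4$. Hence it is bounded on $Y_3$,
and then on $W^{s,p}$ for $0\leq s\leq k$. As $k$ can be arbitrarily large, i.\
follows.

We turn to ii. On $L^2$ we have
\[S_q=(I-P_{q-1})\mathcal H_qP_q,\qquad S_q^*=P_q\mathcal H_q^*(I-P_{q-1}).\]
The first formula, i., and Proposition \ref{PropYao} give the estimate for $S_q$.
By duality, Proposition \ref{PropYao} also shows that $\mathcal H_q^*$ maps
$W^{k,p}_0$ boundedly to $W^{k+1/m_q,p}$ for each integer $k\geq0$. This gives the
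estimate for $S^*_q$ when $s=0$. By interpolation it remains to treat integers
$s=k\geq n$.

Let $f\in W^{k,p}$ and $v_0=(I-P_{q-1})f$. Then $\|v_0\|_{k,p}\lesssim\|f\|_{k,p}$,
$\vartheta v_0=0$, and $\nu v_0=0$ on $b\D$. We remove the boundary values of $v_0$
one order at a time. Near $b\D$, the operator $\vartheta+\frac12\nu Z$ involves only
derivatives tangent to the level sets of $\rho$. Suppose that $j<k$, that
$v_j\in W^{k,p}$ satisfies $\vartheta v_j=0$, and that its traces of order less than
$j$ vanish. Then $\nu Z^jv_j=0$ on $b\D$. For $j=0$ this is the boundary condition,
and for $j\geq1$ it follows from $Z^{j-1}\vartheta v_j=0$. By the trace theorem
\cite{Tr} there is a form $\alpha_j$ with
$\|\alpha_j\|_{k+1,p}\lesssim\|v_j\|_{k,p}$ whose traces of order at most $j$
vanish, and such that $Z^{j+1}\alpha_j=-2EZ^jv_j$ on $b\D$. On $b\D$ we then have
\[Z^j\vartheta\alpha_j=\nu EZ^jv_j=Z^jv_j.\]
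So $v_{j+1}=v_j-\vartheta\alpha_j$ satisfies $\vartheta v_{j+1}=0$, and its traces of
order less than $j+1$ vanish.

After $k$ steps we have $v_0=v_k+\dbar^*\alpha$, where $v_k\in W^{k,p}_0$ and
$\alpha=\sum\alpha_j\in W^{k+1,p}$ vanishes on $b\D$. Both norms are bounded by
$C\|f\|_{k,p}$. Now $P_{q-1}v_k=0$, and $S_q^*\dbar^*\alpha=P_q\alpha$ because
$\dbar S_q=P_q$. Hence
\[S_q^*f=S_q^*v_0=P_q(\mathcal H_q^*v_k+\alpha),\]
which is bounded in $W^{k+1/m_q,p}$ by $C\|f\|_{k,p}$. This proves ii.

Finally, iii.\ follows from ii.\ and \eqref{EqnRange}, since $m_{q+1}\leq m_q$.
\end{proof}

Let $\mathcal C^\sigma$ denote the H\"older--Zygmund class of order $\sigma>0$ on
$\D$, and put $\mathcal C^0=L^\infty$.

\begin{corollary}\label{CorHolder}
Let $\D$ be a smooth bounded convex domain of finite type in $\C^n$. Let
$1\leq q\leq n$, $\sigma\geq0$, and $0<\varepsilon<1/m_q$. Then
\[\dbar^*N_q:\mathcal C^\sigma\to\mathcal C^{\sigma+1/m_q-\varepsilon}
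\quad\text{and}\quad
N_q:\mathcal C^\sigma\to\mathcal C^{\sigma+2/m_q-\varepsilon}\]
are bounded. If $\sigma>\varepsilon$, then so is
$P_q:\mathcal C^\sigma\to\mathcal C^{\sigma-\varepsilon}$. In particular, the
canonical solution of $\dbar$ satisfies sup-norm estimates in every degree.
\end{corollary}

\begin{proof}
Let $s=\max\{\sigma-\varepsilon/2,0\}$ and $p>4n/\varepsilon$. Then
$\mathcal C^\sigma\subset W^{s,p}$. Apply Theorem \ref{Thm1} and the embedding
$W^{s',p}\subset\mathcal C^{s'-2n/p}$, valid for $s'>2n/p$.
\end{proof}

\begin{remark}\label{RemEnd}
The constant in Lemma \ref{LemLp} grows without bound as $p\to\infty$, since
Marcinkiewicz multipliers need not be bounded on $L^\infty$. Our argument therefore
does not decide whether the estimates for $\dbar^*N_q$ and $N_q$ in Corollary
\ref{CorHolder} hold with $\varepsilon=0$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bea} R. Beals, \emph{Characterization of pseudodifferential operators and
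applications}, Duke Math. J. \textbf{44} (1977), 45--57.

\bibitem{Bel} S. R. Bell, \emph{Biholomorphic mappings and the $\dbar$-problem},
Ann. of Math. \textbf{114} (1981), 103--113.

\bibitem{BC} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping property of
the Bergman kernel}, Math. Z. \textbf{235} (2000), 1--10.

\bibitem{BS} H. P. Boas and E. J. Straube, \emph{Sobolev estimates for the
$\dbar$-Neumann operator on domains in $\C^n$ admitting a defining function that is
plurisubharmonic on the boundary}, Math. Z. \textbf{206} (1991), 81--88.

\bibitem{Ca} D. Catlin, \emph{Necessary conditions for subellipticity of the
$\dbar$-Neumann problem}, Ann. of Math. \textbf{117} (1983), 147--171.

\bibitem{CS} M. \c{C}elik and S. \c{S}ahuto\u{g}lu, \emph{Compactness of the
$\dbar$-Neumann operator and commutators of the Bergman projection with continuous
functions}, J. Math. Anal. Appl. \textbf{409} (2014), 393--398.

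\bibitem{CNS} D.-C. Chang, A. Nagel, and E. M. Stein, \emph{Estimates for the
$\dbar$-Neumann problem in pseudoconvex domains of finite type in $\C^2$}, Acta
Math. \textbf{169} (1992), 153--228.

\bibitem{Cu} A. Cumenge, \emph{Sharp estimates for $\dbar$ on convex domains of
finite type}, Ark. Mat. \textbf{39} (2001), 1--25.

\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry},
Institut Fourier, Grenoble, 2012.

\bibitem{Det} J. Detraz, \emph{Classes de Bergman de fonctions harmoniques}, Bull.
Soc. Math. France \textbf{109} (1981), 259--268.

\bibitem{DFF} K. Diederich, B. Fischer, and J. E. Forn\ae ss, \emph{H\"older
estimates on convex domains of finite type}, Math. Z. \textbf{232} (1999), 43--61.

\bibitem{DF} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and index theorem
for the Bergman metric}, Ann. of Math. \textbf{118} (1983), 593--618.

\bibitem{Du} Y.-H. Du, \emph{Failure of bounded $\dbar$-solvability on pseudoconvex
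domains of finite type}, preprint (2026), arXiv:2611.03127.

\bibitem{FKM} C. L. Fefferman, J. J. Kohn, and M. Machedon, \emph{H\"older estimates
on CR manifolds with a diagonalizable Levi form}, Adv. Math. \textbf{84} (1990),
1--90.

\bibitem{GS} P. C. Greiner and E. M. Stein, \emph{Estimates for the $\dbar$-Neumann
problem}, Princeton University Press, 1977.

\bibitem{Ko1} K. D. Koenig, \emph{On maximal Sobolev and H\"older estimates for the
tangential Cauchy--Riemann operator and boundary Laplacian}, Amer. J. Math.
\textbf{124} (2002), 129--197.

\bibitem{Ko2} K. D. Koenig, \emph{A parametrix for the $\dbar$-Neumann problem on
pseudoconvex domains of finite type}, J. Funct. Anal. \textbf{216} (2004), 243--302.

\bibitem{Mc1} J. D. McNeal, \emph{Estimates on the Bergman kernels of convex
domains}, Adv. Math. \textbf{109} (1994), 108--139.

\bibitem{Mc2} J. D. McNeal, \emph{Invariant metric estimates for $\dbar$ on some
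pseudoconvex domains}, Ark. Mat. \textbf{39} (2001), 121--136.

\bibitem{MS} J. D. McNeal and E. M. Stein, \emph{Mapping properties of the Bergman
projection on convex domains of finite type}, Duke Math. J. \textbf{73} (1994),
177--199.

\bibitem{NS} A. Nagel and E. M. Stein, \emph{The $\dbar_b$-complex on decoupled
boundaries in $\C^n$}, Ann. of Math. \textbf{164} (2006), 649--713.

\bibitem{NN} Yu. Nesterov and A. Nemirovskii, \emph{Interior-point polynomial
algorithms in convex programming}, SIAM, 1994.

\bibitem{Ste} E. M. Stein, \emph{Singular integrals and differentiability properties
of functions}, Princeton University Press, 1970.

\bibitem{St} E. J. Straube, \emph{Lectures on the $L^2$-Sobolev theory of the
$\dbar$-Neumann problem}, European Mathematical Society, 2010.

\bibitem{Tr} H. Triebel, \emph{Interpolation theory, function spaces, differential
operators}, North-Holland, 1978.

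\bibitem{Wo} T. H. Wolff, \emph{A note on interpolation spaces}, Harmonic analysis
(Minneapolis, 1981), Lecture Notes in Math. \textbf{908}, Springer, 1982, 199--204.

\bibitem{Yao} L. Yao, \emph{Sobolev and H\"older estimates for homotopy operators of
the $\dbar$-equation on convex domains of finite multitype}, J. Math. Anal. Appl.
\textbf{538} (2024), 128238.

\end{thebibliography}

\end{document}
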